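\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newtheorem{tho}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\title{\Large\bf On the asymptotic stability of superfluid flows\\ past an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract} - {\small We study the Gross--Pitaevskii equation outside an impenetrable obstacle in $\R^3$, with a uniform stream at infinity. For every smooth nontrapping obstacle with the Neumann condition, we prove that the slow steady flow is asymptotically stable: small perturbations create no vortices, they scatter to free sound waves, and the force on the obstacle tends to zero. The same holds at any subsonic speed, with the Dirichlet or the Neumann condition, for steady flows whose linearization satisfies a weighted resolvent bound.}
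\vskip0.2cm
\noindent{\small Keywords: Gross--Pitaevskii equation, exterior domain, asymptotic stability, scattering.}\\
{\small AMS Subject Classifications: 35Q55, 35B35, 35B40, 76Y05.}

\section{Introduction}

Let $K\subset\R^3$ be a compact obstacle with smooth boundary and connected complement $\Omega$. We consider a superfluid which streams past $K$ with velocity $c\in\R^3$ at infinity:
\begin{equation}\label{GP}
\begin{array}{ll}
i\Psi_t+\Delta\Psi=\big(|\Psi|^2-1-\frac14|c|^2\big)\Psi&\mbox{in }(0,T)\times\Omega,\\[3pt]
\cB\Psi=0&\mbox{on }(0,T)\times\partial\Omega,\\[3pt]
\Psi=\Psi_0&\mbox{on }\{0\}\times\Omega .
\end{array}
\end{equation}
Here $\cB\Psi$ is either $\partial_\nu\Psi$ or $\Psi$, and $\Psi$ behaves like $e^{ic\cdot x/2}$ for large $|x|$. The density is $|\Psi|^2$, the velocity is $2\nabla\arg\Psi$, and the speed of sound is $\sqrt2$. With $\nu$ the outer normal of $\Omega$, the force on the obstacle is
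\begin{equation}\label{force}
\cF(t)=\int_{\partial\Omega}\mathbb T\nu\,dS,\qquad
\mathbb T=4\re(\nabla\overline\Psi\otimes\nabla\Psi)+(|\Psi|^4-\Delta|\Psi|^2)I .
\end{equation}

Superfluidity means that a slow enough stream exerts no drag. In the Gross--Pitaevskii model this was observed numerically, for a disk, by Frisch, Pomeau and Rica \cite{FPR}; see \cite{PNB} for computations with both boundary conditions. Several rigorous results are available for the Neumann problem. Lin and Zhang \cite{LZ} studied the semiclassical limit on finite time intervals. Anton \cite{An} proved global well-posedness in the energy space for $c=0$ and nontrapping $K$. Lin and Wei \cite{LW} constructed vortex-free steady flows when the healing length is small. For obstacles modelled by a potential, steady flows are discussed in \cite[Section 5.2]{BGS}.

The large time behaviour has been determined in two simpler situations. Without an obstacle, small perturbations of the constant state scatter. In dimension three this is due to Gustafson, Nakanishi and Tsai \cite{GNT} for weighted data, and to Guo, Hani and Nakanishi \cite{GHN} for data in the energy space with one angular derivative. If the obstacle is replaced by a particle with a smooth potential, and the field equation is linearized, subsonic motion is asymptotically stable \cite{EFG,FG,Le}.

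Our aim is to decide whether the steady flow past a hard obstacle attracts the nearby solutions of the nonlinear problem \eqref{GP}. We know of no earlier result on this question, even for a ball in a fluid at rest.

To state the results we fix $\delta\in(0,\frac1{100}]$ and an odd integer $k\ge21/\delta$, and we set
\[
a=\tfrac12+\delta,\qquad b=\tfrac32+\delta,\qquad\gamma=3-\delta,\qquad
\|f\|_{H^j_\theta}=\|\jb x^\theta f\|_{H^j},\qquad L^2_\theta=H^0_\theta ,
\]
where $\jb x=(1+|x|^2)^{1/2}$. A {\it steady flow} is a smooth time independent solution $\Phi$ of \eqref{GP}$_{1,2}$ such that, for large $|x|$ and every $\alpha$,
\begin{equation}\label{tail}
|\partial^\alpha(|\Phi|^2-1)|+|\partial^\alpha(2\Phi^{-1}\nabla\Phi-ic)|\le C_\alpha|x|^{-\gamma}.
\end{equation}
Let $E$ be a smooth function without zeros in $\overline\Omega$, with $\partial_\nu E=0$ and $E=\Phi$ for large $|x|$. If $\Phi$ has no zeros in $\overline\Omega$ we take $E=\Phi$; otherwise $E$ is obtained by cutting off $\log\Phi$. We write $\Psi=\Phi+Eu$ and identify $u=u_1+iu_2$ with $(u_1,u_2)$. Then \eqref{GP} becomes
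\begin{equation}\label{pert}
u_t=Lu+\cN(x,u),\qquad \cB u=0,\qquad u(0)=u_0,
\end{equation}
where
\[
L=L_c+V,\qquad L_c=\begin{pmatrix}-c\cdot\nabla&-\Delta\\ \Delta-2&-c\cdot\nabla\end{pmatrix}.
\]
Here $V$ is a first order operator, and $\cN$ is a polynomial in $u$ with terms of degree two and three. We call $u_0$ {\it admissible} if it is smooth, rapidly decreasing with all its derivatives, and if all the time derivatives at $t=0$, computed from the equation, satisfy the boundary condition. Every $u_0\in C_0^\infty(\Omega)$ is admissible.

\begin{tho}\label{T1}
Let $K$ be nontrapping and $\cB=\partial_\nu$. There is $c_0>0$ such that, for $|c|\le c_0$, there exist a steady flow $\Phi$ without zeros and a number $\varepsilon_0>0$ with the following property. If $u_0$ is admissible and $\varepsilon:=\|u_0\|_{H^{k+7}_3}\le\varepsilon_0$, then \eqref{pert} has a unique global smooth solution, rapidly decreasing in $x$, and for all $t\ge0$ and $R>0$
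\begin{equation}\label{main1}
\|u(t)\|_{H^{k-2}(\Omega)}\le C\varepsilon,\qquad
\|u(t)\|_{C^2(\overline\Omega\cap B_R)}+|\cF(t)|\le C_R\,\varepsilon\,\jb{ct}^{-1+5\delta}.
\end{equation}
Moreover, there is a solution $w_+$ of $\partial_tw_+=L_cw_+$ in the whole of $\R^3$ such that
\begin{equation}\label{main2}
\lim_{t\to\infty}\Big(\|u(t)-w_+(t)\|_{H^{k-2}(\Omega)}+\|u(t)\|_\infty+|\cF(t)|\Big)=0 .
\end{equation}
If $c\ne0$, then $\cF\in L^1(0,\infty)$.
\end{tho}

In particular, for $\varepsilon_0$ small, $\Psi=\Phi(1+u)$ never vanishes, so no vortex is shed. The size of the obstacle is arbitrary. The smallness of $c$, the geometry and the boundary condition enter only through the construction of $\Phi$ and through one linear estimate. To state it, we regard $L$ as an operator in $L^2(\Omega;\C^2)$ with domain $\{Y\in H^2:\cB Y=0\}$.

\begin{tho}\label{T2}
Let $|c|<\sqrt2$, let $\cB$ be either boundary operator, and let $\Phi$ be a steady flow. Assume that $\lambda-L$ is invertible for $\re\lambda>0$, and that
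\begin{equation}\label{R}
\sup_{\re\lambda>0}\|(\lambda-L)^{-1}\|_{L^2_b\to H^1_{-a}}<\infty .
\end{equation}
Then there is $\varepsilon_0>0$ for which all the assertions of Theorem \ref{T1} on $u$ and $\cF$ hold.
\end{tho}

We verify \eqref{R} only in the setting of Theorem \ref{T1}. Thus, for the Dirichlet condition or for faster flows, our result is conditional. We do not claim that the regularity assumption or the rate in \eqref{main1} is optimal.

We now describe the method. The nonlinearity is quadratic, and in three dimensions the usual Strichartz estimates do not control it. As in \cite{GHN}, we gain decay from angular regularity. As in Keel, Smith and Sogge \cite{KSS}, we pair this spatial decay with a local energy estimate. The difficulty is that the rotations which commute with $\partial_t-L_c$ are
\[
Z=(x-ct)\times\nabla ,
\]
and at the obstacle they have size $|c|t$. Hence the reflected wave is regular with respect to $Z$ only if the incident wave decays like $t^{-1}$ near $K$.

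The main observation (Lemma \ref{ang}) is that one angular derivative gives almost this decay, in $L^2_t$, along every subsonic line. The small loss becomes a small power of $|x-ct|$ in the estimate of the reflected wave (Corollary \ref{locsrc}), and the quadratic terms can absorb such a power (Lemma \ref{nlsrc}).

To use this, we split the solution into a solution of a Cauchy problem and a corrector driven by its values near the obstacle. Splittings of this kind are well known; see \cite{SS} for the wave equation and \cite{Ma} for the Stokes system. The singularity at zero frequency is removed by a variant, with compactly supported kernel, of the quadratic transformation of \cite{GNT}.

The paper is organized as follows. Section \ref{S2} collects known inequalities, the local theory and the construction of the steady flow. Section \ref{S3} treats the linear equation in $\R^3$, and Section \ref{S4} the linear equation in $\Omega$. In Section \ref{S5} we derive the a priori estimate for \eqref{pert}. The theorems are proved in Section \ref{S6}.

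\section{Notation and preliminary results}\label{S2}

Besides $a,b,\gamma,k$ we use the exponents
\[
a'=\gamma-b=\tfrac32-2\delta,\qquad s_0=a'-a=1-3\delta,\qquad s=1-4\delta,
\]
\[
\sigma=1-7\delta,\qquad\mu=\tfrac5{12}+\delta,\qquad r=k-\tfrac12 .
\]
Since $\delta\le\frac1{100}$, we have
\begin{equation}\label{room}
2\mu+6\delta\le\sigma .
\end{equation}
We set $\varrho=\jb{x-ct}$ and $\Lambda=(1+|x|^2+|ct|^2)^{1/2}$. A {\it weight} $\varpi$ is a product of powers of $\jb x$, $\varrho$ and $\Lambda$. It satisfies $|\partial_x^\alpha\varpi|\les\varpi$ uniformly in $t$. The symbol $L^pX$ stands for $L^p(0,T;X)$, and no constant depends on $T$.

The letters $N>0$ and $R,R'\ge1$ denote dyadic numbers. By $P_N$ we denote radial Littlewood--Paley projections, and by $1_R$ the characteristic function of the ball $B_R$. We fix $\chi_0,\chi\in C_0^\infty(\R^3;[0,1])$ with $\chi_0=1$ near $K$ and $\chi=1$ within distance $2$ of $\supp\chi_0$.

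In the region where $E=\Phi$, equation \eqref{pert} reads
\[
u_t=i\Delta u+2i\Phi^{-1}\nabla\Phi\cdot\nabla u-i|\Phi|^2\eta(u)(1+u),\qquad\eta(u)=2u_1+|u|^2 .
\]
Put
\[
\cN_\infty(u)=\big(\eta(u)u_2,\;-|u|^2-\eta(u)u_1\big).
\]
By \eqref{tail}, the coefficients of $V$ and of $\cN-\cN_\infty$ are $O(\jb x^{-\gamma})$ with all their derivatives. In particular $V:H^1_{-a'}\to L^2_b$ is bounded. In the variable $Eu$ the operator $L$ is a bounded perturbation of $i\Delta$, so it generates a group in $L^2$.

An {\it expression of order $n$ and degree $d$} is a finite sum of terms
\[
A(x)\,\partial^{\alpha_1}u_{i_1}\cdots\partial^{\alpha_p}u_{i_p},\qquad p\ge d,\quad|\alpha_1|+\dots+|\alpha_p|\le n,
\]
where $A$ is bounded with all its derivatives. If $u$ solves \eqref{pert}, the time derivative of such an expression has order $n+2$ and degree $d$.

\begin{lemma}\label{moser}
Let $P$ be an expression of order $n$ and degree $d\ge1$, and let $\|u\|_\infty\le C$. Then, for every weight,
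\begin{equation}\label{mos1}
\|\varpi P\|_{L^2(\Omega)}\les\|u\|_\infty^{d-1}\|\varpi u\|_{H^n(\Omega)} .
\end{equation}
In $\R^3$ we have $\|\varpi h\|_{H^r}\sim\|\varpi\jb D^rh\|_2$. If $P$ is a polynomial vanishing to second order at $0$ and $\|h\|_\infty\le1$, then
\begin{equation}\label{mos2}
\|\varpi_1\varpi_2P(h)\|_{H^r}\les\|\varpi_1h\|_\infty\|\varpi_2h\|_{H^r}.
\end{equation}
\end{lemma}

\begin{proof}
Apply the Gagliardo--Nirenberg--Moser inequalities on cells of unit size, where the weights are comparable to constants, and sum the squares. For the localization of the $H^r$ norm and the equivalence of the weighted norms see \cite[2.4.7]{Tr} and \cite[4.2.2]{ET}.
\end{proof}

We use the Christ--Kiselev lemma \cite{CK} in a form which allows the norms to depend on time.

\begin{lemma}\label{CK}
Let $1\le p<q\le\infty$. Let $|\cdot|_t$ be lower semicontinuous, possibly infinite, seminorms on a Banach space $X$, such that $\big\||f|_t\big\|_{L^q}\le\|f\|_X$. If $\Gamma(0)=0$ and
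\[
\|\Gamma(t)-\Gamma(t')\|_X\le\|\alpha\|_{L^p(t',t)}\qquad\mbox{for all }t'<t,
\]
then $\big\||\Gamma(t)|_t\big\|_{L^q}\les\|\alpha\|_{L^p}$.
\end{lemma}

\begin{proof}
By successive bisections, divide $(0,T)$ into $2^j$ intervals of equal $|\alpha|^p$-mass. Let $\Gamma_j(t)$ be the value of $\Gamma$ at the left end of the interval containing $t$. Then $\Gamma_j-\Gamma_{j-1}$ takes at most $2^j$ values, each of norm at most $2^{-j/p}\|\alpha\|_{L^p}$. Its contribution is therefore at most $2^{j/q-j/p}\|\alpha\|_{L^p}$, and we sum in $j$.
\end{proof}

\begin{lemma}\label{local}
For admissible $u_0$, problem \eqref{pert} has a unique maximal smooth solution, rapidly decreasing in $x$. It continues as long as $\|u(t)\|_\infty$ stays bounded. If $\varepsilon=\|u_0\|_{H^{k+7}_3}$ is small, it exists beyond $t=1$, and
\begin{equation}\label{short}
\sup_{0\le t\le1}\|u(t)\|_{H^{k+1}_3}\les\varepsilon .
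\end{equation}
\end{lemma}

\begin{proof}
The function $\psi=Eu$ solves $i\psi_t+\Delta\psi=P(\psi)$, where $P$ is a polynomial in $\psi,\overline\psi,\Phi,\overline\Phi$ with $P(0)=0$. The domain $\mathbb D=\{\psi\in H^2:\cB\psi=0\}$ of $\Delta$ is an algebra, stable under conjugation and under multiplication by $\Phi$. So $P$ is smooth on $\mathbb D$, and the contraction principle gives a unique local solution in $C([0,T];\mathbb D)$. The continuation criterion follows from \eqref{mos1} and Gronwall's lemma. By the compatibility conditions we may differentiate the integral equation repeatedly in $t$, so that all $\partial_t^j\psi$ belong to $C([0,T];\mathbb D)$. By elliptic regularity $\psi$ is smooth.

Put $e_{l,m}=\sum_{j\le m}\|\jb x^l\partial_t^j\psi\|_2$. While $\psi$ is bounded, \eqref{mos1} and elliptic regularity give $e_{l,m}\sim\|\psi\|_{H^{2m}_l}$. The weighted $L^2$ identity, applied first with truncated weights, gives
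\[
\tfrac d{dt}e_{l,m}\les e_{l,m}+l\,e_{l-1,m+1}.
\]
Induction on $l$ proves the rapid decay. Taking $2m=k+7-2l$, $l=0,\dots,3$, we obtain \eqref{short}.
\end{proof}

The obstacle is {\it nontrapping} if all generalized billiard rays leave each ball in a uniformly bounded time. Smooth strictly convex obstacles are examples. We use only the following known consequence, where $\Delta_\nu$ is the Neumann Laplacian.

\begin{lemma}\label{NT}
If $K$ is nontrapping, then for every $\phi\in C_0^\infty(\R^3)$
\[
\sup_{z\in\C\setminus[0,\infty)}\|\phi(-\Delta_\nu-z)^{-1}\phi\|_{L^2(\Omega)\to H^1(\Omega)}<\infty .
\]
\end{lemma}

\begin{proof}
For large $|z|$ this is the theorem of Vainberg \cite{Va}, combined with the propagation results of Melrose and Sj\"ostrand \cite{MS}; see also \cite[Theorem 4.43]{DZ}. For bounded $z$ it is the classical limiting absorption principle. In dimension three this includes $z=0$, because a harmonic function which decays at infinity and satisfies the Neumann condition vanishes.
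\end{proof}

We close this section with the steady flow; compare \cite{LW}.

\begin{lemma}\label{steady}
Let $\cB=\partial_\nu$. For small $|c|$ there is a steady flow without zeros for which the coefficients of $V$ are bounded by $C|c|\jb x^{-\gamma}$, with $C$ independent of $c$.
\end{lemma}

\begin{proof}
Set $\Phi=\exp\big(\beta+\frac i2(c\cdot x+\varphi)\big)$, with $\beta,\varphi$ real, and $h=\nabla\varphi$. The equations are
\[
\nabla\cdot\big(e^{2\beta}(c+h)\big)=0,\qquad
(2-\Delta)\beta=|\nabla\beta|^2-(e^{2\beta}-1-2\beta)-\tfrac14(|c+h|^2-|c|^2),
\]
with $(c+h)\cdot\nu=\partial_\nu\beta=0$ on $\partial\Omega$.

Take $p>3/\delta$, so that $\jb x^{\gamma p}$ is a Muckenhoupt $A_p$ weight. By \cite{FS}, the Helmholtz projection $\mathbb Q$ onto gradients is bounded in $\jb x^{-\gamma}L^p(\Omega)$. By local elliptic estimates it is also bounded in $\jb x^{-\gamma}W^{1,p}$. Moreover, $(2-\Delta_\nu)^{-1}$ maps $\jb x^{-\gamma}L^p$ into $\jb x^{-\gamma}W^{2,p}$, as one sees by conjugating with an equivalent, slowly varying weight that is constant near $K$.

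The field $c^*=\frac12\nabla\times(\chi\,c\times x)$ is solenoidal, compactly supported, and equal to $c$ near $K$. Hence the first equation and its boundary condition follow from
\[
h=-\mathbb Q\big[c^*+(e^{2\beta}-1)(c+h)\big].
\]
Except for $c^*$, all terms on the right hand sides are at least quadratic in $(c,h,\beta)$ and contain $h$ or $\beta$. So we have a contraction in a ball of radius $C|c|$ of $\jb x^{-\gamma}(W^{1,p}\times W^{2,p})$. Sobolev's inequality gives
\[
|h|+|\beta|+|\nabla\beta|\le C|c|\jb x^{-\gamma},
\]
and local elliptic estimates give \eqref{tail}.
\end{proof}

\section{The linearized Cauchy problem}\label{S3}

In this section the constants are uniform for $c$ in compact subsets of $\{|c|<\sqrt2\}$. Let
\[
H(\rho)=\rho\sqrt{2+\rho^2},\qquad U(\rho)=\rho/\sqrt{2+\rho^2}.
\]
The same letters denote the multipliers $H(|D|)$ and $U(|D|)$. We have
\[
H'\ge\sqrt2,\qquad H'\sim\jb\rho,\qquad H''\sim\rho/\jb\rho,\qquad|H^{(j)}|\les\jb\rho\rho^{1-j}.
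\]
A real field $w$ solves
\begin{equation}\label{cauchy}
w_t=L_cw+F\ \mbox{ in }(0,T)\times\R^3,\qquad w(0)=0,
\end{equation}
if and only if $w=(U\re z,\im z)$, where
\begin{equation}\label{duh}
z(t)=S(t)\int_0^tS(-t')(U^{-1}F_1+iF_2)\,dt',\qquad S(t)f(x)=(e^{-itH}f)(x-ct).
\end{equation}
The fields $Z$ commute with radial multipliers, and $ZS(t)=S(t)Z_0$, where $Z_0=x\times\nabla$.

We begin with resolvent estimates. A {\it symbol of scale $N$} is a function $m$ supported in $N/4\le|\xi|\le4N$ with $|\partial^\alpha m|\les N^{-|\alpha|}$. We set
\[
\beta_N(R)=R^{1/2}\min(1,NR).
\]

\begin{lemma}\label{block}
Let $m$ be a symbol of scale $N$, $\omega=c\cdot\xi\pm H(|\xi|)$, $\re\lambda>0$ and $g=(\lambda+i\omega)^{-1}$. Then, in the operator norm of $L^2$,
\begin{align}
\|1_R(mg)(D)1_{R'}\|&\les\jb N^{-1}\beta_N(R)\beta_N(R'),\label{bl1}\\
\|1_R(m\nabla_{\lambda,c}\,g)(D)1_{R'}\|&\les(R+R'+N^{-1})\jb N^{-1}\beta_N(R)\beta_N(R').\label{bl2}
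\end{align}
\end{lemma}

\begin{proof}
We use Agmon's reduction to one variable \cite{Ag}. By a partition of unity and a rotation, we may assume that $m$ is supported in a ball whose radius is a small fixed multiple of $N$, and that on the doubled ball
\[
|\partial_1\omega|\sim\jb N,\qquad|\partial_1^2\omega|\les\jb N/N .
\]
Fix $\xi'=(\xi_2,\xi_3)$. We claim that the inverse Fourier transform of $mg$ in $\xi_1$ is $O(\jb N^{-1})$.

If $\im\lambda+\omega(\cdot,\xi')$ has no zero in the doubled ball, then $|g|\les(N\jb N)^{-1}$ on $\supp m$, and the claim follows. If it has a zero $\xi_1^*$, then $g$ differs by $O((N\jb N)^{-1})$ from
\[
\big(\re\lambda+i\,\partial_1\omega(\xi_1^*,\xi')(\xi_1-\xi_1^*)\big)^{-1}.
\]
The inverse transform of this function is a one-sided exponential of size $O(\jb N^{-1})$, and that of $m$ is bounded in $L^1$. This proves the claim.

By Plancherel's theorem in $x'$, the operator $(mg)(D)$ maps $L^1_{x_1}L^2_{x'}$ into $L^\infty_{x_1}L^2_{x'}$ with norm $O(\jb N^{-1})$. Let $\widetilde P_N$ be a smooth projection equal to one on $\supp m$. Its kernel is $O(1)$ in $L^1$ and $O(N)$ in $L^1_{x_1}L^2_{x'}$. Hence
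\[
\|\widetilde P_N1_Rf\|_{L^1_{x_1}L^2_{x'}}\les\min(R^{1/2},NR^{3/2})\|f\|_2=\beta_N(R)\|f\|_2 .
\]
This bound and its dual give \eqref{bl1}.

Next, $\partial_\lambda g=-g^2$ and $\nabla_cg=-i\xi g^2$. With $W=\nabla\omega/|\nabla\omega|^2$ we have
\[
mg^2=i\nabla_\xi\cdot(mWg)-i\big(\nabla_\xi\cdot(mW)\big)g .
\]
Both $\jb NmW$ and $N\jb N\nabla_\xi\cdot(mW)$ are symbols of scale $N$. A derivative $\partial_{\xi_j}$ corresponds to a commutator with $x_j$, which costs a factor $R+R'$. So \eqref{bl2} follows from \eqref{bl1}.
\end{proof}

\begin{lemma}\label{freeres}
For $\re\lambda>0$ the operator $G_c(\lambda)=(\lambda-L_c)^{-1}$ maps $L^2(\R^3)$ into $H^2(\R^3)$. Uniformly in $\re\lambda>0$ and $\tau\in[-1,1]$,
\begin{gather}
\|G_c(\lambda)\|_{L^2_b\to H^1_{-a}}\les1,\label{fr1}\\
\|G_{c'}(\lambda+i\tau)-G_c(\lambda)\|_{L^2_b\to H^1_{-a'}}\les(|\tau|+|c-c'|)^{s_0}.\label{fr2}
\end{gather}
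\end{lemma}

\begin{proof}
With $\tilde\lambda=\lambda+ic\cdot\xi$, the symbol of $G_c(\lambda)$ is
\[
\frac1{\tilde\lambda^2+H^2}\begin{pmatrix}\tilde\lambda&|\xi|^2\\-2-|\xi|^2&\tilde\lambda\end{pmatrix}.
\]
This proves the first assertion. The entries are linear combinations of $U^j(\tilde\lambda\pm iH)^{-1}$, $j=-1,0,1$.

Let $\theta=0$ in the case of \eqref{fr1} and $\theta=s_0$ in the case of \eqref{fr2}. We combine \eqref{bl1} and \eqref{bl2}, using
\[
R+R'+N^{-1}\le N^{-1}(1+NR)(1+NR').
\]
Apart from the factor $(|\tau|+|c-c'|)^\theta$, a frequency $N\le1$ contributes at most
\[
CN^{-1-\theta}\sum_RR^{-a-\theta}\beta_N(R)(1+NR)^\theta\;\sum_{R'}R'^{-b}\beta_N(R')(1+NR')^\theta .
\]
Since $\theta+\delta<1$, the first sum is $O(N^{\theta+\delta})$ and the second is $O(N)$. The contribution is thus $O(N^\delta)$, which is summable.

A frequency $N>1$ contributes at most
\[
C\sum_{R,R'}R^{-a-\theta}R'^{-b}(RR')^{1/2}(R+R')^\theta\les1 .
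\]
Here $|\omega|\sim N^2$. So, for all but boundedly many $N>1$, we have $|\lambda+i\omega|\gtrsim N^2$ along the whole segment joining the two values of the parameters. By Plancherel's theorem these frequencies contribute $O(N^{-1})$. The sum over $N$ is therefore bounded.
\end{proof}

\begin{lemma}\label{smooth}
The following estimates hold:
\begin{gather}
\|S(t)f\|_{L^2H^k_{-a}}\les\|f\|_{H^r},\label{sm1}\\
\|\jb D^{1/2}U^{-1}S(t)f\|_{L^2L^2_{-b}}\les\|f\|_2,\label{sm2}\\
\|\varrho^{-\mu}S(t)f\|_{L^{12/5}L^2}\les\|f\|_2 .\label{sm3}
\end{gather}
\end{lemma}

\begin{proof}
Kato's theorem \cite{Ka} states that, for $A$ self-adjoint and $B$ bounded,
\[
\|Be^{-itA}f\|^2_{L^2(\R;L^2)}\les\sup_{\re\lambda>0}\|B(\lambda+iA)^{-1}B^*\|\,\|f\|_2^2 .
\]
So \eqref{bl1} gives
\[
\|1_RS(t)P_Nf\|_{L^2(\R;L^2)}\les\jb N^{-1/2}\beta_N(R)\|P_Nf\|_2 .
\]
We have $\sum_RR^{-a}\beta_N(R)\les1$ and $\sum_RR^{-b}\beta_N(R)\les U(N)$. The functions $S(t)P_Nf$ have time frequencies of size $N\jb N$, so they are almost orthogonal in $L^2(\R_t)$. This proves \eqref{sm2} and
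\[
\|\jb D^{1/2}S(t)f\|_{L^2L^2_{-a}}\les\|f\|_2,
\]
which implies \eqref{sm1}. The last bound with $c=0$ gives, after a translation, $\|\varrho^{-a}S(t)f\|_{L^2L^2}\les\|f\|_2$. Since $\mu\ge5a/6$, H\"older's inequality and the conservation of the $L^2$ norm yield \eqref{sm3}.
\end{proof}

Let $X$ be the space with norm $\|f\|_X=\|f\|_{H^r}+\|Z_0f\|_2$. The first term in \eqref{an2} below is of the same nature as the estimates with angular regularity in \cite{St,GHN}. The second term gives the decay at the obstacle.

\begin{lemma}\label{ang}
For $j=0,1$,
\begin{gather}
\|\nabla^jS(t)f\|_{L^6L^\infty}\les\|f\|_{H^3},\label{an1}\\
\|\varrho^{1-\delta}\nabla^jS(t)f\|_{L^6L^\infty}+\sup_{x\in\R^3}\|\varrho^{1-\delta}\nabla^jS(t)f(x)\|_{L^2_t}\les\|f\|_X .\label{an2}
\end{gather}
\end{lemma}

\begin{proof}
{\it One-dimensional estimates.} Let $h$ be supported in $\rho\sim N$, with values in a Hilbert space, and put
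\[
I(t,y)=\int e^{i(y\rho-tH(\rho))}h(\rho)\,d\rho .
\]
For every function $y(t)$ with Lipschitz constant at most $|c|$, we claim that
\begin{equation}\label{1d}
\|I\|_{L^6_tL^\infty_y}+\|I(t,y(t))\|_{L^2_t}\les\jb N^{1/6}\|h\|_{L^2}.
\end{equation}
By the $TT^*$ argument it suffices to consider the kernel
\[
\mathcal K(t,y)=\int e^{i(y\rho-tH)}\phi(\rho/N)\,d\rho,\qquad\phi\in C_0^\infty(0,\infty).
\]
Van der Corput's lemma gives $|\mathcal K|\les\min\big(N,|tN/\jb N|^{-1/2}\big)$. Hence $\|\mathcal K\|_{L^3_tL^\infty_y}\les\jb N^{1/3}$, and Young's inequality bounds the first term. If $|y|\le|c||t|$, then $|y-tH'|\gtrsim\jb N|t|$, because $|c|<\sqrt2$. Two integrations by parts give $|\mathcal K|\les N(1+N\jb N|t|)^{-2}$. This function is bounded in $L^1_t$, which bounds the second term.

{\it Plane wave decomposition.} Let $\|g\|_\sharp$ denote either $\|g\|_{L^6_tL^\infty_x}$ or $\|g(t,x_0-ct)\|_{L^2_t}$, with $x_0$ fixed. For \eqref{an2} we have to bound $\|\jb x^{1-\delta}\nabla^je^{-itH}f\|_\sharp$. With $f_N=P_Nf$, we write
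\[
e^{-itH}f_N(x)=\int_{S^2}A(t,x\cdot\theta,\theta)\,d\theta,
\]
where
\[
A(t,y,\theta)=(2\pi)^{-3}\int_0^\infty e^{i(y\rho-tH(\rho))}\widehat{f_N}(\rho\theta)\rho^2\,d\rho .
\]
By \eqref{1d} and Minkowski's inequality,
\begin{equation}\label{triv}
\|e^{-itH}f_N\|_\sharp\les\big\|\,\|A(t,x\cdot\theta,\theta)\|_{L^2_\theta}\big\|_\sharp\les N\jb N^{1/6}\|f_N\|_2 .
\end{equation}
Summing in $N$ we obtain \eqref{an1}.

Define $B$ like $A$, with $-i\rho$ in place of $\rho^2$, so that $\partial_yB=A$. Let $R\le|x|\le2R$ and $NR\ge2$, and put $\epsilon=(NR)^{-2}$. On $S^2$ we use the coordinates $\tau=\theta\cdot x/|x|$ and the azimuth $\varphi$, so that $d\theta=d\tau\,d\varphi$. The caps $|\tau|>1-\epsilon$ have area $O(\epsilon)$, and there we apply the Cauchy--Schwarz inequality. On the rest of the sphere we use
\[
|x|\,A(t,|x|\tau,\theta)=\frac d{d\tau}\big[B(t,|x|\tau,\theta)\big]-(\nabla_\theta B)(t,|x|\tau,\theta)\cdot\partial_\tau\theta .
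\]
Here $|\partial_\tau\theta|^2=(1-\tau^2)^{-1}$, whose integral over $|\tau|\le1-\epsilon$ is $O(\log NR)$. The same integral and the Cauchy--Schwarz inequality show that the means of any $g\in H^1(S^2)$ over the circles $\tau=\pm(1-\epsilon)$ are $O(\log(NR)\|g\|_{H^1})$. Therefore
\begin{align*}
|e^{-itH}f_N(x)|\les{}&\frac1{NR}\|A(t,x\cdot\theta,\theta)\|_{L^2_\theta}+\frac{\log NR}R\|(\nabla_\theta B)(t,x\cdot\theta,\theta)\|_{L^2_\theta}\\
&+\frac{\log NR}R\sum_\pm\|B(t,\pm(1-\epsilon)|x|,\cdot)\|_{H^1(S^2)} .
\end{align*}
Along $x=x_0-ct$, the functions $x\cdot\theta$ and $(1-\epsilon)|x|$ have Lipschitz constant at most $|c|$. So \eqref{1d} applies to every term, in the last case with values in $H^1(S^2)$. Moreover,
\[
\|\rho\widehat{f_N}(\rho\theta)\|_{L^2(d\rho;H^1(S^2))}\les\|f_N\|_2+\|Z_0f_N\|_2 .
\]
When $NR<2$, and on the unit ball, we use \eqref{triv} instead. Since $[Z_0,\nabla]$ is a combination of the $\partial_i$, we obtain in all cases, for $j=0,1$,
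\[
\|1_{\jb x\sim R}\nabla^je^{-itH}f_N\|_\sharp\les N^{\delta/2}\jb N^3R^{-1+\delta/2}\|f\|_X .
\]
By \eqref{triv} the left hand side is also $O(N^{\delta/2}\jb N^{3-r}\|f\|_X)$. Take the geometric mean of the two bounds with exponents $1-\frac\delta4$ and $\frac\delta4$. As $r\delta\ge20$, the result is
\[
O\big(N^{\delta/2}\jb N^{-2}R^{-1+3\delta/4}\|f\|_X\big).
\]
Multiplying by $R^{1-\delta}$ and summing in $N$ and $R$, we get \eqref{an2}.
\end{proof}

We introduce a dispersive norm, for functions on $\R^3$, and a local norm, for functions on $\R^3$ or on $\Omega$:
\begin{align*}
\cD(w)={}&\|w\|_{L^\infty H^r}+\|\varrho^{-\mu}w\|_{L^{12/5}H^r}\\
&+\|\varrho^{-\mu-6\delta}Zw\|_{L^{12/5}L^2}+\|\varrho^\sigma(|w|+|\nabla w|)\|_{L^6L^\infty},\\
\cL(w)={}&\|w\|_{L^2H^k_{-a}}+\|\Lambda^sw\|_{L^2H^1_{-a'}} .
\end{align*}

\begin{coro}\label{hom}
We have $\cD(S(t)f)+\cL(S(t)f)\les\|f\|_X$.
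\end{coro}

\begin{proof}
By Lemmas \ref{smooth} and \ref{ang}, only the second term of $\cL$ remains. Let $g=|S(t)f|+|\nabla S(t)f|$. As $b>\frac32$, estimates \eqref{an2} and \eqref{sm1} give
\[
\|\jb x^{-b}\varrho^{1-\delta}g\|_{L^2L^2}+\|\jb x^{-a}g\|_{L^2L^2}\les\|f\|_X .
\]
We have $a'=s_0b+(1-s_0)a$ and $s\le(1-\delta)s_0$. So H\"older's inequality bounds $\|\jb x^{-a'}\varrho^sg\|_{L^2L^2}$. Finally, $\Lambda\les\varrho+\jb x$ and $a'-s\ge a$.
\end{proof}

\begin{coro}\label{locsrc}
The solution of \eqref{cauchy} satisfies
\[
\cD(w)\les\|F\|_{L^2H^{k-1}_b}+\|\Lambda^sF\|_{L^2L^2_b}.
\]
\end{coro}

\begin{proof}
Normalize the right hand side to one. By duality, \eqref{sm2} gives, for every interval $I$ and every integer $j\ge0$,
\begin{equation}\label{dual}
\Big\|\int_IS(-t)(U^{-1}F_1+iF_2)\,dt\Big\|_{H^{j+1/2}}\les\|F\|_{L^2(I;H^j_b)} .
\end{equation}
All the time exponents in $\cD$ exceed $2$, so Lemma \ref{CK} applies to \eqref{duh}. With $j=k-1$ it bounds the first two terms of $\cD(w)$.

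For the other two, decompose smoothly $F=\sum_RF_R$, with $\Lambda\sim R$ on $\supp F_R$, and let $w_R$ be the corresponding solutions. We have $\|F_R\|_{L^2H^{k-1}_b}\les1$ and $\|F_R\|_{L^2L^2_b}\les R^{-s}$. Since $3/(k-1)\le\delta$ and $|x-ct|\les\Lambda$, interpolation gives
\[
\|F_R\|_{L^2H^3_b}\les R^{-1+5\delta},\qquad\|ZF_R\|_{L^2L^2_b}\les R^{5\delta}.
\]
We apply \eqref{dual} to $F_R$ and $ZF_R$, and then Lemma \ref{CK}, first in the space $X$ and next in $H^3$. By \eqref{sm3}, Lemma \ref{ang} and $|Zw_R|\les\varrho|\nabla w_R|$, we find
\begin{align*}
\|\varrho^{-\mu}Zw_R\|_{L^{12/5}L^2}+\|\varrho^{1-\delta}(|w_R|+|\nabla w_R|)\|_{L^6L^\infty}&\les R^{5\delta},\\
\|\varrho^{-\mu-1}Zw_R\|_{L^{12/5}L^2}+\big\||w_R|+|\nabla w_R|\big\|_{L^6L^\infty}&\les R^{-1+5\delta}.
\end{align*}
Combine these by H\"older's inequality, with powers $1-6\delta$ and $6\delta$. Since $(1-\delta)(1-6\delta)\ge\sigma$, the last two terms of $\cD(w_R)$ are $O(R^{-\delta})$. We conclude by summing in $R$.
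\end{proof}

\section{An auxiliary linear initial boundary value problem}\label{S4}

We now consider
\begin{equation}\label{ibvp}
v_t=Lv+g\ \mbox{ in }(0,T)\times\Omega,\qquad\cB v=0,\qquad v=0\ \mbox{ for $t$ near }0 .
\end{equation}
We compare exterior and free resolvents by means of cut-off functions, as is customary in obstacle scattering; see \cite{DZ,Vo}. Let $\re\lambda>0$, let $Y$ belong to the domain of $L$, and put $f=(\lambda-L)Y$. Then
\begin{equation}\label{cut}
(1-\chi)Y=G_c(\lambda)(g_0+g_1),\qquad(\lambda-L_c)(\chi Y)=\chi(f+VY)-g_0,
\end{equation}
where
\[
g_0=[L_c,\chi]Y,\qquad g_1=(1-\chi)(f+VY).
\]
Given $h\in H^2(\R^3)$, we set
\begin{equation}\label{glue}
Y'=\chi Y+(1-\chi_0)h,\qquad e=(1-\chi)Y-h .
\end{equation}
Then $Y'$ belongs to the domain of $L$, $Y-Y'=(1-\chi_0)e$, and $h=-e$ near $\supp\chi_0$.

\begin{lemma}\label{slow}
Let $K$ be nontrapping and $\cB=\partial_\nu$. If $|c|$ is small, the flow of Lemma \ref{steady} satisfies the hypotheses of Theorem \ref{T2}.
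\end{lemma}

\begin{proof}
All constants in this proof are independent of $c$. Let $\Omega'=\Omega\cap B$, where $B$ is a ball containing $\supp\chi$.

We first consider $L_0$ in $\Omega$, with the Neumann condition. With $A=-\Delta_\nu$ and $m^2=1-\lambda^2$,
\[
(\lambda-L_0)^{-1}=\big((A+1)^2-m^2\big)^{-1}\begin{pmatrix}\lambda&A\\-2-A&\lambda\end{pmatrix}.
\]
Let $\re\lambda>0$ and $|\lambda-1|\ge\frac12$. Then $|m|\sim\jb\lambda$ and $-1\pm m\notin[0,\infty)$. By partial fractions, the entries are combinations of $(A+1\mp m)^{-1}$ with bounded coefficients, so Lemma \ref{NT} applies. For $|\lambda-1|\le\frac12$ we use the spectral theorem. Hence, uniformly in $\re\lambda>0$,
\begin{equation}\label{rest}
\|(\lambda-L_0)^{-1}f'\|_{H^1(\Omega')}\les\|f'\|_2\qquad\mbox{if }\supp f'\subset\overline{\Omega'} .
\end{equation}

Now let $f=(\lambda-L)Y\in L^2_b$. By \eqref{cut}, \eqref{fr1} and Lemma \ref{steady},
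\begin{equation}\label{far}
\|Y\|_{H^1_{-a}}\les\|f\|_{L^2_b}+|c|\,\|Y\|_{H^1_{-a}}+\|Y\|_{H^1(\Omega')} .
\end{equation}
Choose $h=G_0(\lambda)g_0$ in \eqref{glue}. Then
\[
e=G_c(\lambda)g_1+(G_c(\lambda)-G_0(\lambda))g_0,
\]
and Lemma \ref{freeres} gives
\[
\|e\|_{H^1(B)}\les\|f\|_{L^2_b}+|c|^{s_0}\|Y\|_{H^1_{-a}} .
\]
By \eqref{cut},
\[
(\lambda-L_0)Y'=\chi(f+VY)-c\cdot\nabla(\chi Y)-[L_0,\chi_0]e .
\]
The right hand side is supported in $\overline{\Omega'}$. From \eqref{rest} and $Y=Y'+(1-\chi_0)e$ we deduce
\[
\|Y\|_{H^1(\Omega')}\les\|f\|_{L^2_b}+|c|^{s_0}\|Y\|_{H^1_{-a}} .
\]
For small $|c|$, this and \eqref{far} yield $\|Y\|_{H^1_{-a}}\les\|f\|_{L^2_b}$. In particular $\lambda-L$ is injective.

It remains to prove surjectivity. By \eqref{cut} and local elliptic regularity, every $Y$ in the domain satisfies
\[
\|Y\|_{H^2}\le C_\lambda\big(\|(\lambda-L)Y\|_2+\|Y\|_{H^1_{-a}}\big).
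\]
The embedding $H^2\subset H^1_{-a}$ is compact, so $\lambda-L$ is semi-Fredholm for $\re\lambda>0$. Its index is constant on this half-plane, and it vanishes for large real $\lambda$.
\end{proof}

From now on we work under the hypotheses of Theorem \ref{T2}, and we write $\cR(\lambda)=(\lambda-L)^{-1}$.

\begin{lemma}\label{holder}
For $\re\lambda>0$ and $\tau\in\R$,
\[
\|\cR(\lambda+i\tau)-\cR(\lambda)\|_{L^2_b\to H^1_{-a'}}\les|\tau|^{s_0}.
\]
\end{lemma}

\begin{proof}
By \eqref{R} we may assume $|\tau|\le1$. Let $\|f\|_{L^2_b}=1$ and $Y=\cR(\lambda)f$. Then $\|g_0+g_1\|_{L^2_b}\les1$. Choose $h=G_c(\lambda+i\tau)(g_0+g_1)$ in \eqref{glue}. By \eqref{fr2}, $\|e\|_{H^1_{-a'}}\les|\tau|^{s_0}$. By \eqref{cut},
\[
(\lambda+i\tau-L)Y'=f+i\tau\chi Y+V(1-\chi_0)e-[L_c,\chi_0]e .
\]
The last three terms are $O(|\tau|^{s_0})$ in $L^2_b$, because $V$ maps $H^1_{-a'}$ into $L^2_b$. So \eqref{R} gives
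\[
\|Y'-\cR(\lambda+i\tau)f\|_{H^1_{-a}}\les|\tau|^{s_0}.
\]
Since $Y-Y'=(1-\chi_0)e$, the lemma follows.
\end{proof}

\begin{lemma}\label{ext}
Let $v$ solve \eqref{ibvp} and be smooth in $t$ with values in every $H^n(\Omega)$. Then
\begin{equation}\label{exte}
\cL(v)\les\sum_{2j\le k-1}\|\partial_t^jg\|_{L^2H^{k-1-2j}_b}+\|\Lambda^sg\|_{L^2L^2_b}.
\end{equation}
\end{lemma}

\begin{proof}
Extend $g$ by zero for $t>T$, and $v$ by Duhamel's formula. For large $\re\lambda$ the Laplace transforms satisfy $\widehat v(\lambda)=\cR(\lambda)\widehat g(\lambda)$. By \eqref{R}, the right hand side belongs to the Hardy space of the half-plane $\re\lambda>0$ with values in $H^1_{-a}$. The Paley--Wiener theorem gives $\|v\|_{L^2H^1_{-a}}\les\|g\|_{L^2L^2_b}$. The time derivatives of $v$ also have zero initial data, so in the same way
\begin{equation}\label{base}
\|\partial_t^jv\|_{L^2H^1_{-a}}\les\|\partial_t^jg\|_{L^2L^2_b},\qquad2j\le k-1 .
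\end{equation}
For $2j\le k-3$, elliptic regularity gives
\[
\|\partial_t^jv\|_{H^{k-2j}_{-a}}\les\|\partial_t^{j+1}v\|_{H^{k-2j-2}_{-a}}+\|\partial_t^jg\|_{H^{k-2j-2}_{-a}}+\|\partial_t^jv\|_{H^1_{-a}} .
\]
Descending induction from $j=(k-1)/2$, together with \eqref{base}, bounds $\|v\|_{L^2H^k_{-a}}$.

For the weighted term we write
\[
\widehat v(\lambda+i\tau)-\widehat v(\lambda)=\cR(\lambda+i\tau)\big(\widehat g(\lambda+i\tau)-\widehat g(\lambda)\big)+\big(\cR(\lambda+i\tau)-\cR(\lambda)\big)\widehat g(\lambda).
\]
By Plancherel's theorem and Lemma \ref{holder},
\[
\|(e^{-i\tau t}-1)v\|_{L^2H^1_{-a'}}\les\|(e^{-i\tau t}-1)g\|_{L^2L^2_b}+|\tau|^{s_0}\|g\|_{L^2L^2_b}.
\]
Put $\tau=|c|y$, square, and integrate against $y^{-1-2s}dy$ over $(0,1)$. Since $s<s_0$ and
\[
1+\int_0^1|e^{-iy|c|t}-1|^2y^{-1-2s}\,dy\sim\jb{ct}^{2s},
\]
we get $\|\jb{ct}^sv\|_{L^2H^1_{-a'}}\les\|\jb{ct}^sg\|_{L^2L^2_b}$. Finally, $\Lambda\les\jb{ct}+\jb x$ and $a'-s\ge a$.
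\end{proof}

\section{Consequences of Section \ref{S3} and Section \ref{S4} for the nonlinear problem}\label{S5}

Fix a real radial $\kappa\in C_0^\infty(B_1)$ with $\int\kappa=1$. For a real field $h=(h_1,h_2)$ on $\R^3$ we set
\[
q=\tfrac12\kappa*|h|^2,\qquad Q=(q,0),\qquad J=h_1\nabla h_2-h_2\nabla h_1 .
\]
Suppose that $h_t=L_ch+\cN_\infty(h)+f$. Multiplying by $h$, we find
\[
(\partial_t+c\cdot\nabla)\tfrac12|h|^2=-\nabla\cdot J-\eta(h)h_2+h\cdot f .
\]
Hence $w=h+Q$ solves
\begin{equation}\label{nf}
w_t=L_cw+M(h)+f+\big(\kappa*(h\cdot f),0\big),
\end{equation}
where
\begin{align*}
M_1(h)&=\eta(h)h_2-\kappa*(\eta(h)h_2)-\nabla\cdot\kappa*J,\\
M_2(h)&=(2-\Delta)q-|h|^2-\eta(h)h_1 .
\end{align*}
The gain is that $U^{-1}M_1$ has no singularity at zero frequency. Moreover, $Q$ and $M(h)$ are supported within distance one of $\supp h$.

\begin{lemma}\label{nlsrc}
Let $h$ be smooth and rapidly decreasing in $x$, with $|h|\le1$, and let $0\le\zeta(t)\le1$. The solution $w^{\rm I}$ of \eqref{cauchy} with $F=\zeta M(h)$ satisfies
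\[
\cD(w^{\rm I})+\cL(w^{\rm I})\les\cD(h)^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal M=U^{-1}M_1+iM_2$. The multipliers $U^{-1}(1-\widehat\kappa)$, $\jb\xi^nU^{-1}\xi\widehat\kappa$ and $\jb\xi^n\widehat\kappa$ are bounded for every $n$. So $\jb D^r\mathcal M$ is a finite sum of bounded multipliers applied to $J$ and to functions $\jb D^rP(h)$, with $P$ as in \eqref{mos2}.

Next, $Z$ commutes with $\Delta$ and $\nabla\cdot J=h_1\Delta h_2-h_2\Delta h_1$. Thus, for each component of $Z$,
\[
Z\nabla\cdot J=\nabla\cdot\big(Zh_1\nabla h_2-h_2\nabla Zh_1+h_1\nabla Zh_2-Zh_2\nabla h_1\big).
\]
Here $h_i\nabla Zh_j=\nabla(h_iZh_j)-Zh_j\nabla h_i$. Therefore $Z\mathcal M$ is a finite sum of bounded multipliers applied to functions dominated by $(|h|+|\nabla h|)|Zh|$.

Bounded multipliers commute with $S(t)$. So the dual of \eqref{sm3}, together with \eqref{mos2} and \eqref{room}, gives for every interval $I$
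\begin{equation}\label{incr}
\Big\|\int_IS(-t)\zeta\mathcal M\,dt\Big\|_X\les\|\alpha\|_{L^{12/7}(I)},
\end{equation}
where
\[
\alpha(t)=\|\varrho^\sigma(|h|+|\nabla h|)\|_\infty\big(\|\varrho^{-\mu}h\|_{H^r}+\|\varrho^{-\mu-6\delta}Zh\|_2\big).
\]
Since $\frac16+\frac5{12}=\frac7{12}$, we have $\|\alpha\|_{L^{12/7}}\le\cD(h)^2$. All the time exponents in $\cD$ and $\cL$ exceed $\frac{12}7$, so Corollary \ref{hom} and Lemma \ref{CK} conclude the proof.
\end{proof}

Let $u$ be the solution of Lemma \ref{local} on $[0,T]$, with $T\ge1$ and $\varepsilon$ small. From now on $h=(1-\chi)u$, extended by zero to $\R^3$, and
\[
\cA=\cA(T)=\|u\|_{L^\infty H^{k-2}(\Omega)}+\cL(u)+\cD(h).
\]

\begin{lemma}\label{apriori}
There are $\varepsilon_1,C>0$, independent of $T$, such that $\cA\le\varepsilon_1$ implies $\cA\le C(\varepsilon+\cA^2)$.
\end{lemma}

\begin{proof}
Take $\varepsilon_1$ so small that $|u|\le C\cA\le1$. The field $h$ solves $h_t=L_ch+\cN_\infty(h)+f$, with
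\[
f=[L_c,\chi]u+(1-\chi)\big(Vu+\cN(x,u)\big)-\cN_\infty(h).
\]
Observe that $\jb x^\gamma f$ is an expression of order one and degree one.

Let $\zeta(t)\in[0,1]$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\ge1$. By \eqref{nf},
\begin{equation}\label{split}
\zeta(h+Q)=w^{\rm I}+w^{\rm II},
\end{equation}
where $w^{\rm I}$ is the field of Lemma \ref{nlsrc}, and $w^{\rm II}$ solves \eqref{cauchy} with
\[
F=\zeta f+\zeta\big(\kappa*(h\cdot f),0\big)+\zeta'(h+Q).
\]
Since $\kappa$ is radial, $Zq=\kappa*(h\cdot Zh)$. Since $\kappa$ has compact support, convolution with it, or with its derivatives, is bounded in all our weighted spaces. Together with Lemma \ref{nlsrc} this gives
\begin{equation}\label{quad}
\cD(Q)+\cL(Q)+\cD(w^{\rm I})+\cL(w^{\rm I})\les\cA^2 .
\end{equation}
By \eqref{short} we also have
\begin{equation}\label{init}
\cD((1-\zeta)h)+\cL((1-\zeta)u)\les\varepsilon .
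\end{equation}

{\it The local norm.} We introduce the corrector
\[
v=\zeta(u+Q)-(1-\chi_0)w^{\rm I}.
\]
Near $\partial\Omega$ it equals $\zeta u$, so $\cB v=0$. Subtracting the equation for $h$ from \eqref{nf} and adding \eqref{pert}, we obtain
\[
(\partial_t-L)(u+Q)=M(h)+F',
\]
where
\[
F'=\cN(x,u)-\cN_\infty(h)-VQ+\big(\kappa*(h\cdot f),0\big).
\]
As $\chi_0M(h)=0$, the corrector solves \eqref{ibvp} with
\[
g=\zeta F'+\zeta'(u+Q)+V(1-\chi_0)w^{\rm I}-[L_c,\chi_0]w^{\rm I}.
\]
We estimate the contribution of each term to the right hand side of \eqref{exte}.

Every term of $F'$ is an expression of order one and degree two, possibly convolved with $\kappa$ or $\nabla\kappa$, and it carries a coefficient $O(\jb x^{-\gamma})$. Since $b-\gamma=-a'\le-a$, estimate \eqref{mos1} bounds the contribution of $\zeta F'$ by $C\cA\,\cL(u)\le C\cA^2$.

The contribution of $\zeta'(u+Q)$ is $O(\varepsilon)$, by \eqref{short} and \eqref{mos1}, because $b+s<3$.

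The equation for $w^{\rm I}$, \eqref{mos1} and \eqref{quad} give, for $2j\le k-1$,
\[
\|\partial_t^jw^{\rm I}\|_{L^2H^{k-2j}_{-a}}\les\|w^{\rm I}\|_{L^2H^k_{-a}}+\sum_{i<j}\|\partial_t^i(\zeta M(h))\|_{L^2H^{k-2-2i}_{-a}}\les\cA^2 .
\]
In the last two terms of $g$, first order operators with coefficients $O(\jb x^{-\gamma})$ act on $w^{\rm I}$. By the last estimate and the bound for $\cL(w^{\rm I})$, their contribution is $O(\cA^2)$.

Thus Lemma \ref{ext} gives $\cL(v)\les\varepsilon+\cA^2$. By \eqref{quad} and \eqref{init},
\begin{equation}\label{Lu}
\cL(u)\les\varepsilon+\cA^2 .
\end{equation}

{\it The dispersive norm.} By \eqref{mos1}, \eqref{short} and \eqref{Lu},
\begin{equation}\label{Fb}
\|F\|_{L^2H^{k-1}_b}+\|\Lambda^sF\|_{L^2L^2_b}\les\varepsilon+\cL(u)\les\varepsilon+\cA^2 .
\end{equation}
Corollary \ref{locsrc} gives the same bound for $\cD(w^{\rm II})$. By \eqref{split}--\eqref{init}, $\cD(h)\les\varepsilon+\cA^2$.

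{\it The uniform bound.} The part $h=(1-\chi)u$ is controlled by $\cD(h)$. By \eqref{mos1}, $\|\chi u_t\|_{L^2H^{k-2}}\les\cL(u)$. Hence
\[
\|\chi u\|^2_{L^\infty H^{k-2}}\les\varepsilon^2+\|\chi u\|_{L^2H^{k-2}}\|\chi u_t\|_{L^2H^{k-2}}\les(\varepsilon+\cA^2)^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}\label{S6}

\subsection{\it Proof of Theorem \ref{T2}.}

{\sc Existence}. By Lemma \ref{local}, $\cA(T)$ is finite and continuous on the maximal interval of existence, and $\cA(1)\les\varepsilon$. If $\varepsilon_0$ is small, Lemma \ref{apriori} and a continuity argument give $\cA(T)\les\varepsilon$ on this interval. In particular $u$ stays bounded, so it is global, and
\begin{equation}\label{glob}
\cA(\infty)\les\varepsilon .
\end{equation}
This contains the first estimate in \eqref{main1}. Uniqueness is part of Lemma \ref{local}.

{\sc Local decay and the force}. Let $\Omega_R=\Omega\cap B_R$, with $R$ large. We interpolate between the two terms of $\cL(u)$, using $5/(k-1)\le\delta$, and then use the equation. This gives
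\[
\|\jb{ct}^{1-5\delta}u\|_{L^2H^6(\Omega_R)}+\|\jb{ct}^{1-5\delta}u_t\|_{L^2H^4(\Omega_R)}\le C_R\varepsilon .
\]
So $\jb{ct}^{1-5\delta}u$ belongs to $H^1(0,\infty;H^4(\Omega_R))$. Hence it is bounded by $C_R\varepsilon$ in $C^2(\overline{\Omega_R})$, and it tends to zero as $t\to\infty$.

For the steady flow, the tensor $\mathbb T$ in \eqref{force} is divergence free. By \eqref{tail} it differs from a constant by $O(|x|^{-\gamma})$. Since $\gamma>2$, its flux through large spheres tends to zero, so the steady force vanishes. Therefore $|\cF(t)|\les\|u(t)\|_{C^2(\overline{\Omega_R})}$. This completes the proof of \eqref{main1} and shows that $\cF(t)\to0$. Moreover $\jb{ct}^{1-5\delta}\cF\in L^2(0,\infty)$, so $\cF$ is integrable if $c\ne0$.

{\sc Scattering}. Let $w=h+Q$ and $z=U^{-1}w_1+iw_2$. By \eqref{split}, \eqref{incr}, \eqref{dual}, \eqref{Fb} and \eqref{glob}, the function $S(-t)z(t)$ has a limit $z_+$ in $H^r$. Put
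\[
w_+(t)=\big(U\re S(t)z_+,\;\im S(t)z_+\big).
\]
Then $\partial_tw_+=L_cw_+$ and $\|w(t)-w_+(t)\|_{H^r}\to0$.

The function $\|w_+(t)\|_\infty$ is Lipschitz continuous, and by \eqref{an1} it belongs to $L^6(0,\infty)$. So it tends to zero. As $\|Q\|_\infty\les\varepsilon\|h\|_\infty$, also $\|h(t)\|_\infty\to0$. Consequently
\[
\|Q(t)\|_{H^r}\les\|h(t)\|_\infty\|h(t)\|_2\to0 .
\]
Finally, $\chi u\in H^1(0,\infty;H^{k-2})$, so $\chi u(t)\to0$ in $H^{k-2}$. Since $u=\chi u+w-Q$, we obtain \eqref{main2}.\hfill$\Box$

\subsection{\it Proof of Theorem \ref{T1}.}

For small $|c|$, Lemma \ref{steady} provides a steady flow without zeros. By Lemma \ref{slow} it satisfies the hypotheses of Theorem \ref{T2}, and all the assertions follow.\hfill$\Box$

{\small
\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, {\it Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).
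\bibitem{An} R. Anton, {\it Global existence for defocusing cubic NLS and Gross--Pitaevskii equations in three dimensional exterior domains}, J. Math. Pures Appl. 89 (2008); arXiv:math/0701304.
\bibitem{BGS} F. B\'ethuel, P. Gravejat and J.-C. Saut, {\it Existence and properties of travelling waves for the Gross--Pitaevskii equation}, Contemp. Math. 473 (2008); arXiv:0902.3804.
\bibitem{CK} M. Christ and A. Kiselev, {\it Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{DZ} S. Dyatlov and M. Zworski, {\it Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.
\bibitem{ET} D. E. Edmunds and H. Triebel, {\it Function Spaces, Entropy Numbers, Differential Operators}, Cambridge Univ. Press, 1996.
\bibitem{EFG} D. Egli, J. Fr\"ohlich, Z. Gang, A. Shao and I. M. Sigal, {\it Hamiltonian dynamics of a particle interacting with a wave field}, Comm. Partial Differential Equations 38 (2013); arXiv:1211.6154.
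\bibitem{FS} R. Farwig and H. Sohr, {\it Weighted $L^q$-theory for the Stokes resolvent in exterior domains}, J. Math. Soc. Japan 49 (1997).
\bibitem{FPR} T. Frisch, Y. Pomeau and S. Rica, {\it Transition to dissipation in a model of superflow}, Phys. Rev. Lett. 69 (1992), 1644.
\bibitem{FG} J. Fr\"ohlich and Z. Gang, {\it Ballistic motion of a tracer particle coupled to a Bose gas}, Adv. Math. 259 (2014); arXiv:1302.0429.
\bibitem{GHN} Z. Guo, Z. Hani and K. Nakanishi, {\it Scattering for the 3D Gross--Pitaevskii equation}, Comm. Math. Phys. 359 (2018); arXiv:1611.08320.
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, {\it Scattering theory for the Gross--Pitaevskii equation in three dimensions}, Commun. Contemp. Math. 11 (2009); arXiv:0803.3208.
\bibitem{Ka} T. Kato, {\it Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).
\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge, {\it Almost global existence for some semilinear wave equations}, J. Anal. Math. 87 (2002).
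\bibitem{Le} T. L\'eger, {\it Scattering for a particle interacting with a Bose gas}, Comm. Partial Differential Equations 45 (2020); arXiv:1902.03012.
\bibitem{LW} F. Lin and J. Wei, {\it Superfluids passing an obstacle and vortex nucleation}, Discrete Contin. Dyn. Syst. 39 (2019); arXiv:1804.09750.
\bibitem{LZ} F. Lin and P. Zhang, {\it Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain}, Arch. Ration. Mech. Anal. 179 (2006).
\bibitem{Ma} P. Maremonti, {\it On the $L^p$-$L^q$ estimates of the gradient of solutions to the Stokes problem}, arXiv preprint, 2018.
\bibitem{MS} R. B. Melrose and J. Sj\"ostrand, {\it Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).
\bibitem{PNB} C.-T. Pham, C. Nore and M.-\'E. Brachet, {\it Boundary layers and emitted excitations in nonlinear Schr\"odinger superflow past a disk}, Physica D 210 (2005), 203.
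\bibitem{SS} H. F. Smith and C. D. Sogge, {\it Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations 25 (2000).
\bibitem{St} J. Sterbenz, {\it Angular regularity and Strichartz estimates for the wave equation}, with an appendix by I. Rodnianski, Int. Math. Res. Not. (2005).
\bibitem{Tr} H. Triebel, {\it Theory of Function Spaces II}, Birkh\"auser, 1992.
\bibitem{Va} B. R. Vainberg, {\it On the short wave asymptotic behaviour of solutions of stationary problems and the asymptotic behaviour as $t\to\infty$ of solutions of non-stationary problems}, Russian Math. Surveys 30 (1975).
\bibitem{Vo} G. Vodev, {\it Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014).
\end{thebibliography}}
\end{document}
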